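\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conj*}{Conjecture}

\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\title[One more relation]
{Random triangular groups do not collapse\\ under one more relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random triangular group $\Gamma(n,t)$ has $n$ generators and $t$ random relations of length three. It becomes trivial when $t$ is roughly $n^{3/2}$. We show that if $t\le n^{3/2-\eps}$, then with probability $1-o(1)$ it remains infinite after adding any single relation, however long, even one chosen with full knowledge of the presentation. Thus, at densities between $1/3$ and $1/2$, almost every triangular presentation solves Wiegold's problem: it defines a perfect group, here also hyperbolic and Kazhdan, which is not the normal closure of one element.
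\end{abstract}

\maketitle

Let $S$ be a set of $n$ generators, and let $R$ be chosen uniformly at random among all sets of $t$ cyclically reduced words of length three in the letters $S\cup S^{-1}$. The group $\Gamma(n,t)=\langle S|R\rangle$ is the \textit{random triangular group}, and $\frac{\ln t}{3\ln n}$ is its \textit{density}. A statement holds a.a.s.\ if its probability tends to $1$ as $n\to\infty$. We write $\ncl{w}$ for the normal closure of an element $w$. The \textit{weight} of a group is the least number of relations one has to add to make it trivial.

\.Zuk \cite{Z} (see also \cite{O,KK}) showed that a.a.s.\ $\Gamma(n,t)$ has Kazhdan's property (T) at densities above $1/3$, is infinite and hyperbolic at densities below $1/2$, and is trivial at densities above $1/2$. Antoniuk, \L uczak and \'Swi\c{a}tkowski \cite{ALS} proved that $Cn^{3/2}$ relations suffice for the collapse, and Antoniuk, Friedgut and \L uczak \cite{AFL} proved that its threshold is sharp.

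These results tell how many \emph{random} relations the group can survive. They leave open the possibility that, long before the threshold, it can be destroyed by one well chosen relation. Above density $1/3$ the group is perfect, so its abelianization is no obstacle. A union bound is of no use either, since the relation may be arbitrarily long. In fact, the question whether there is any finitely generated perfect group of weight greater than one, asked by Wiegold in 1976, was answered only recently by Chen and Lodha \cite{CL}. Their examples are free products of left-orderable groups and groups which map onto such products, so none of them has property (T). Our main result is the following.

\begin{theorem}\label{th1}
For every $\eps>0$ there exists a constant $C_1$ such that if $t\le n^{3/2-\eps}$, then a.a.s.\ the following holds for all $w\in\Gamma(n,t)$ simultaneously. The group $\Gamma(n,t)/\ncl{w}$ is infinite. Moreover, $\ncl{w}$ is a free group, unless $w$ is conjugate to a word involving at most $C_1$ distinct generators.
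\end{theorem}

\begin{corollary}\label{cor}
If $n^{1+\eps}\le t\le n^{3/2-\eps}$, then a.a.s.\ $\Gamma(n,t)$ is a perfect hyperbolic group with property {\rm (T)} and of weight greater than one.
\end{corollary}

Most of the argument is deterministic. By a theorem of Gromov and Delzant \cite{D}, in a hyperbolic group the normal closure of a suitable high power of an element of infinite order is free. We show that when the subgroups of small rank are free, there is usually no need to take a power.

\begin{theorem}\label{th2}
There exists an absolute constant $r_0$ with the following property. Let $\Gamma$ be a hyperbolic group in which all subgroups generated by $r_0$ elements are free and quasiconvex. Then there are finitely many such subgroups $H_1,\dots,H_k$ such that $\ncl{w}$ is free for every $w\in\Gamma$ not conjugate into any of them.
\end{theorem}

An arbitrary word $w$ need not satisfy any small cancellation condition. The idea is to place it in a free subgroup $H$ of bounded rank which absorbs its long self-overlaps, and to use as relations the whole normal closure of $w$ in $H$. To this family we apply the following case of the small cancellation theorem of Dahmani, Guirardel and Osin \cite[Proposition~6.23 and Theorem~5.3]{DGO}. From now on $\Gamma$ is generated by a finite set $S$, its Cayley graph $X$ is $\delta$-hyperbolic with $\delta\ge1$, and $Y^{+a}$ is the $a$-neighborhood of a set $Y\subseteq X$.

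\begin{lemma}\label{sc}
There exists an absolute constant $0<\lambda<1$ such that the following holds. Let $1\ne N\trianglelefteq H\le\Gamma$, and let $Y\subseteq X$ be non-empty, $H$-invariant and $A$-quasiconvex, where $A\ge\delta$. Suppose that each non-trivial element of $N$ moves each point of $X$ by at least $\tau\ge A/\lambda$, and that
$$\operatorname{diam}\big(Y^{+21A}\cap gY^{+21A}\big)\le\lambda\tau\qquad\text{for all } g\in\Gamma\setminus H.$$
Then the normal closure of $N$ in $\Gamma$ is a free product of conjugates of $N$.
\end{lemma}

To match the formulation in \cite{DGO}, note that $X$ is $A$-hyperbolic, $Y^{+A}$ is $10A$-strongly quasiconvex, and the last condition forces $H$ to be the normalizer of $N$.

To bound $\tau$ from below we need a quantitative form of Magnus's Freiheitssatz. It is a variant, with a boundary term, of the dependence theorem of Louder and Wilton \cite{LW2}, and we prove it by their method. Our graphs may have loops and multiple edges. The \textit{rank} $\rk\Theta$ of a graph is its first Betti number, and a path is \textit{reduced} if it does not backtrack.

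\begin{lemma}\label{frei}
Let $v$ and $u$ be non-empty cyclically reduced closed paths in a finite connected graph $\Theta$. Suppose that $v$ is not a proper power and that $u$ lies in the normal closure of $v$ in $\pi_1\Theta$. Then there are a finite connected graph $\Theta'$ and a map of graphs $\Theta'\to\Theta$ such that $v$ and $u$ lift to closed paths which together cover $\Theta'$, and each edge crossed by the lift of $v$ is crossed by the lift of $u$ at least $\max\{1,\rk\Theta'-1\}$ times.
\end{lemma}

\begin{proof}
View $v$ as a map from a subdivided circle $Z$ to $\Theta$. By \cite{LW1} it has a \textit{stacking}: there is a continuous $h\colon Z\to\mathbb R$ such that $(v,h)\colon Z\to\Theta\times\mathbb R$ is injective. The cells (vertices or edges) of $Z$ over a given cell of $\Theta$ are linearly ordered by $h$, and if an edge $x$ is above $x'$, then each endpoint of $x$ is above the corresponding endpoint of $x'$.

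Take a van Kampen diagram $D$ for $u$ with the least number $F\ge1$ of faces. Each cell $x$ of $Z$ has one copy in each face, and by minimality the $F$ copies of an edge are distinct edges of $D$. Let $\Theta'$ be obtained from the $1$-skeleton of $D$ by identifying, for each $x$, all copies of $x$.

Make these identifications from top to bottom, separately for vertices and for edges. Let $c(x)$ be the number of classes formed by the copies of $x$ once the cells above $x$ have been dealt with. Dealing with $x$ lowers the number of classes by $c(x)-1$. The $1$-skeleton of $D$ has Euler characteristic $1-F$, so
$$\chi(\Theta')=1-F+\sum_{x\text{ edge of }Z}c(x)-\sum_{y\text{ vertex of }Z}c(y).$$
If $y$ is an endpoint of $x$, a chain of identifications between two copies of $x$ gives one between the corresponding copies of $y$. Hence $c(y)\le c(x)$. Going around $Z$, we see that the difference of the two sums is at least the difference between the largest and the smallest value of $c$ on edges. An edge with nothing above it has $c(x)=F$. Therefore
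\begin{equation}\label{eq:rank}
\rk\Theta'\le c(x)\qquad\text{for every edge $x$ of $Z$.}
\end{equation}

Let $e$ be an edge of $\Theta'$ crossed by $v$, and crossed $k$ times by $u$. Form a graph $G$ whose vertices are the edges of $Z$ mapped to $e$, two of them being adjacent if they have a common copy in $D$. By the definition of $\Theta'$, it is connected. Take a block of $G$ (a maximal connected subgraph with no cut vertex of its own) which contains at most one cut vertex of $G$. Replacing $h$ by $-h$ if necessary, which does not change $\Theta'$, we may assume that the lowest vertex $x$ of this block is not a cut vertex of $G$. The rest of the block is connected or empty, lies above $x$, and contains all neighbors of $x$. So all copies of $x$ in the interior of $D$ are already identified when we come to $x$. At most $k$ copies lie on the boundary, so $c(x)\le k+1$, and \eqref{eq:rank} gives $k\ge\rk\Theta'-1$.

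Finally, if $\rk\Theta'\le1$, then $\Theta'$ is a circle. As $v$ is not a proper power, $Z\to\Theta'$ is a bijection. Then $D$ has no interior edges, and $k\ge1$.
\end{proof}

A \textit{labeled graph} is a finite connected graph whose edges are oriented and labeled by elements of $S$. The labels of the closed paths at a vertex represent a subgroup of $\Gamma$, and we say that the graph \textit{carries} this subgroup and each of its conjugates. For a path $\sigma$, let $|\sigma|$ be its number of edges and $\|\sigma\|$ the length in $\Gamma$ of its label. The graph is \textit{$K$-tight} if $\|\sigma\|\ge|\sigma|/K-K$ for all reduced paths $\sigma$.

If a $K$-tight graph $\Theta$ carries $H$, then $\pi_1\Theta\to H$ is an isomorphism, so $H$ is free. Moreover, the labels define an $H$-equivariant quasi-isometric embedding of the universal cover of $\Theta$ into $X$. By the stability of quasi-geodesics \cite[III.H.1.7]{BH}, there is $A=A(\delta,K)\ge\delta$ such that the image of every subtree is $A$-quasiconvex, and
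\begin{equation}\label{eq:add}
\|\sigma\|\ge\|\sigma_1\|+\dots+\|\sigma_k\|-2kA
\end{equation}
whenever $\sigma_1,\dots,\sigma_k$ are non-overlapping subpaths of a reduced path $\sigma$.

A \textit{core graph} is a labeled graph of positive rank with no vertices of degree one. Its vertices of degree at least three (or one marked vertex, if it is a circle) cut it into at most $3\rk\Theta$ \textit{arcs}. We let $\|\Theta\|$ be the sum of $\|\sigma\|$ over its arcs $\sigma$. The next statement is the main step of the proof.

\begin{proposition}\label{main}
There exists an absolute constant $r_0$, and for all $\delta$ and $K$ a constant $C$, such that the following holds. Suppose that every subgroup of $\Gamma$ generated by $r_0$ elements is carried by a $K$-tight graph. Then for each $w\in\Gamma$ either $\ncl{w}$ is free, or $w$ is conjugate into a subgroup generated by $r_0$ elements of length at most $C$.
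\end{proposition}

\begin{proof}
Put $\eta=\lambda/4$ and $m=\lceil4/\lambda\rceil$, and choose $r_0$ so that $(1-\eta)^{r_0-m-1}\le1/m$. Below, $O(1)$ stands for a quantity bounded in terms of $\delta$ and $K$ only.

Let $w\ne1$. Let $L_r$ be the least value of $\|\Theta\|$ over all core graphs of rank at most $r$ which carry a subgroup containing $w$. Then $L_1\ge L_2\ge\cdots$, and by the choice of $r_0$ there is an $r$ with $m\le r<r_0$ such that
\begin{equation}\label{eq:choice}
L_{r+1}\ge(1-\eta)L_r\qquad\text{or}\qquad L_m\ge mL_r.
\end{equation}
Let $\Theta_0$ realize $L_r$ and carry $H_0\ni w$. A conjugate of $H_0$ is generated by $r$ elements of length at most $2L_r$. So it suffices to show that $\ncl{w}$ is free when $L_r$ is large in terms of $\delta$ and $K$.

We first choose the subgroup $H$. Let $q\le r$ be the least rank of a subgroup of $\Gamma$ containing $H_0$, and let $\mathcal H$ be the family of all such subgroups of rank $q$. No proper free factor of a member of $\mathcal H$ contains $H_0$.

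Suppose that $H\in\mathcal H$ lies in a subgroup $G$ carried by a $K$-tight graph $\Omega$. Let $T$ be the universal cover of $\Omega$, let $f\colon T\to X$ be the $G$-equivariant map given by the labels, let $T_H\subseteq T$ be the minimal $H$-invariant subtree, and put $\Theta_H=T_H/H$. We claim that
\begin{equation}\label{eq:cover}
\|\Theta_H\|\le L_r+O(1).
\end{equation}
Map the universal cover of $\Theta_0$ to $X$, and move the endpoints of its arcs, equivariantly, to nearest vertices of $f(T_H)$. A nearest point projection onto a quasiconvex set increases distances by $O(1)$. We thus get a map $\Theta_0\to\Theta_H$, with image $H_0$ on the level of fundamental groups, which takes each arc $\sigma$ to a reduced path $\sigma'$ with $\|\sigma'\|\le\|\sigma\|+O(1)$. It is onto, as otherwise $H_0$ would lie in a proper free factor of $H$. The endpoints of the paths $\sigma'$ cut the arcs of $\Theta_H$ into $O(1)$ pieces, each of which is a subpath of some $\sigma'$. Now \eqref{eq:cover} follows from \eqref{eq:add}.

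Given a strictly increasing chain $H_1<\dots<H_k$ in $\mathcal H$, take $G=H_k$. The natural maps $\Theta_{H_i}\to\Theta_{H_{i+1}}$ are onto, for the same reason as above, and are not injective. By \eqref{eq:cover} and tightness, $\Theta_{H_1}$ has at most $KL_r+O(1)$ edges, so $k$ is bounded. Hence $\mathcal H$ has a maximal member, which we denote by $H$ from now on. Fix a $K$-tight core graph $\Theta$ carrying $H$, and let $Y\subseteq X$ be the $H$-invariant image of its universal cover.

Next we show that for every $g\notin H$
\begin{equation}\label{eq:overlap}
\operatorname{diam}\big(Y^{+21A}\cap gY^{+21A}\big)\le(1+\eta)L_r-L_{r+1}+O(1).
\end{equation}
By the choice of $q$ and $H$, the group $G=\langle H,g\rangle$ has rank exactly $q+1\le r_0$. It is free, so $G=H*\langle g\rangle$. Take $\Omega$, $T$, $f$ and $\Theta_H$ as above for this $G$. Both $Y$ and $f(T_H)$ are unions of quasi-geodesic axes of the non-trivial elements of $H$, so they are at Hausdorff distance $O(1)$. A point of $T$ close to both $T_H$ and $gT_H$ is close to their intersection or, if they are disjoint, to the point of $T_H$ nearest to $gT_H$. It is therefore enough to bound $\|J\|$ for a segment $J\subseteq T_H\cap gT_H$.

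We do this by a count in the spirit of Gaboriau's work on independent generators \cite{Ga}. Consider an auxiliary graph whose vertices are the edges of $\Theta_H$, in which each edge $j$ of $J$ gives a \textit{link} joining the images of $j$ and $g^{-1}j$. This graph is a forest. Indeed, a cycle of distinct links $j_1,\dots,j_k$ yields edges $e_1,\dots,e_{k+1}=e_1$ of $T_H$, elements $h_i\in H$ and signs $\nu_i$ such that $e_{i+1}=h_ig^{\nu_i}e_i$, where $j_i=ge_i$ if $\nu_i=1$ and $j_i=e_i$ if $\nu_i=-1$. Since $G$ acts freely on $T$, we get $h_kg^{\nu_k}\cdots h_1g^{\nu_1}=1$. In $H*\langle g\rangle$ this requires $h_i=1$ and $\nu_{i+1}=-\nu_i$ for some $i<k$. But then $j_i=j_{i+1}$.

Let $\Omega'$ be the image of $\Theta_H$ in $\Omega$. It is a core graph of rank at most $r+1$ carrying a subgroup which contains $w$, so $\|\Omega'\|\ge L_{r+1}$. Linked edges have the same image in $\Omega'$. Choose a root in each tree of the forest. Assign to each edge of $J$ the end of its link farther from the root, and to each edge of $\Omega'$ a root lying over it. This gives an injection of edge sets
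$$\phi\colon E(J)\sqcup E(\Omega')\longrightarrow E(\Theta_H).$$

To pass from numbers of edges to lengths in $\Gamma$, fix an odd integer $b\ge2AK/\eta$ with $b=O(1)$, and regard $J$ as an arc. Call an edge $e$ of $J$, $\Omega'$ or $\Theta_H$ \textit{regular} if it is the middle edge of a subpath $\pi$ of an arc with $|\pi|=b$. Put $\omega(e)=\|\pi\|/b\le1$ in this case, and $\omega(e)=0$ otherwise. The subpaths of length $b$ of an arc $\sigma$ split into $b$ families, each of which tiles all but fewer than $2b$ edges of $\sigma$. Apply the triangle inequality and \eqref{eq:add} to each family and take the average. We get
$$\|\sigma\|-2b\le\sum_{e\in\sigma}\omega(e)\le\|\sigma\|+2A|\sigma|/b\le(1+\eta)\|\sigma\|+O(1).$$
The two maps $J\to\Theta_H$ and the map $\Theta_H\to\Omega'$ are label-preserving immersions. Thus $\omega(e)=\omega(\phi(e))$ whenever $e$ and $\phi(e)$ are both regular, and only $O(1)$ edges are not regular. Consequently
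$$\|J\|+\|\Omega'\|\le(1+\eta)\|\Theta_H\|+O(1),$$
which together with \eqref{eq:cover} proves \eqref{eq:overlap}.

Now write $w$ as a power of an element $v\in H$ which is not a proper power in $H$, and let $N$ be the normal closure of $v$ in $H$. Represent $v$ and a non-trivial element $u\in N$ by cyclically reduced closed paths in $\Theta$. Let $\Theta'$ be given by Lemma~\ref{frei}; with the labels induced from $\Theta$ it is a core graph. If $\rk\Theta'\le m$, then $\|\Theta'\|\ge L_m$, and $u$ traverses every arc of $\Theta'$. If $\rk\Theta'>m$, then $u$ traverses at least $m$ times each arc of $\Theta$ traversed by $v$. These arcs form a core graph of rank at most $r$, so the sum of their lengths in $\Gamma$ is at least $L_r$. In both cases, applying \eqref{eq:add} in $\Theta$ to the powers of $u$, we find that $\lim_{k\to\infty}\|u^k\|/k\ge\tau$, where
$$\tau=\min\{L_m,mL_r\}-O(1).$$
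In particular, $u$ moves each point of $X$ by at least $\tau$.

If the first inequality in \eqref{eq:choice} holds, then $\tau\ge L_r-O(1)$, while the diameter in \eqref{eq:overlap} is at most $\lambda L_r/2+O(1)$. If the second one holds, then $\tau\ge4L_r/\lambda-O(1)$, while the diameter is at most $2L_r+O(1)$. So for large $L_r$, Lemma~\ref{sc} shows that the normal closure of $N$ in $\Gamma$ is a free product of free groups. Its subgroup $\ncl{w}$ is free as well.
\end{proof}

The hypothesis of Proposition~\ref{main} concerns infinitely many subgroups, but it can be checked on graphs of bounded size. Results of this kind are due to Kapovich and Weidmann \cite{KW}. As we need constants independent of $|S|$, we include a proof, which uses the minimal graphs of Arzhantseva and Olshanskii \cite{AO}.

\begin{lemma}\label{tight}
For all $\delta$, $r$ and $\kappa\colon\mathbb N\to\mathbb N$ there exists $K$ with the following property. Suppose that, for each $s\le K$, every subgroup of $\Gamma$ carried by a graph of rank at most $r$ with at most $s$ edges is carried by a $\kappa(s)$-tight graph with at most $\kappa(s)$ edges. Then every subgroup $H$ generated by $r$ elements is carried by a $K$-tight graph.
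\end{lemma}

\begin{proof}
We proceed in stages. At stage $i$ we have a graph $\Theta$ of rank at most $r$ carrying $H$, and a subgraph $B$ with at most $K_i$ edges whose components are $K_i$-tight, such that
$$c=2(\rk\Theta-\rk B)+(\text{number of components of }B)\le2r-i.$$
We start with $B=\emptyset$ and $K_0=1$. Keeping $B$ and not increasing $\rk\Theta$, choose $\Theta$ with as few edges as possible. Then no vertex outside $B$ has degree one. By counting degrees, $B$ and the vertices of degree at least three cut the rest of $\Theta$ into at most $4r$ arcs. Let $\Lambda_i$ be a constant, depending only on $\delta$, $r$ and $K_i$, to be chosen below.

Suppose that $\Theta$ contains a cycle, or an embedded path joining two distinct vertices of $B$, with at most $\Lambda_i$ edges, none of them in $B$. Adding it to $B$ decreases $c$. Replace the component of $B$ which contains it by a tight graph carrying the same subgroup, given by the hypothesis. Prolong the edges attached to the old component by suitably labeled paths ending in the new one, so that the whole graph still carries $H$. This replacement does not change $c$ and does not increase $\rk\Theta$. We pass to the next stage with $K_{i+1}=K_i+\kappa(K_i+\Lambda_i)$.

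As $c\ge0$, at some stage $i\le2r$ there is no such cycle or path. We claim that then
\begin{equation}\label{eq:local}
|\pi|=O(\|\pi\|+1)\qquad\text{for all reduced paths $\pi$ with }|\pi|\le\Lambda_i,
\end{equation}
where the implied constant depends on $\delta$, $r$ and $K_i$, but not on $\Lambda_i$. Local quasi-geodesics are quasi-geodesics \cite[Chapter~3]{CDP}, so for a large enough $\Lambda_i$ the claim implies that $\Theta$ is tight, with a constant depending only on $\delta$, $r$ and $K_i$. The lemma follows by taking $K$ larger than all these constants and all the numbers $K_i+\Lambda_i$.

Let $\sigma$ be a subpath of a reduced path $\pi$ such that $\sigma$ lies in an arc and $\pi$ crosses each of its edges only once. Join the endpoints of $\pi$ by a new path, with at most $\|\pi\|+2$ edges, which represents the same element of $\Gamma$, and delete the interior of $\sigma$. The new graph has the same rank, contains $B$ and carries $H$. By minimality, $|\sigma|\le\|\pi\|+2$. An embedded path meets each arc in at most two pieces, so
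\begin{equation}\label{eq:exchange}
|\alpha|\le8r(\|\pi\|+2)
\end{equation}
for every embedded subpath $\alpha$ of $\pi$ whose edges lie outside $B$ and are crossed by $\pi$ only once.

If $|\pi|\le\Lambda_i$, then $\pi=\alpha\beta\gamma$, where $\beta$ lies in $B$, the paths $\alpha$ and $\gamma$ are embedded and have no edges in $B$, and some of the three may be empty. Since the components of $B$ are tight, it suffices to bound $|\alpha|+|\gamma|$. If $\alpha$ and $\gamma$ share no edge, we use \eqref{eq:exchange}. Otherwise their union is a tree meeting $B$ in one vertex. Then $\pi=\alpha'\xi^{-1}\beta\xi\gamma'$, where $\beta$ is a non-empty closed path and \eqref{eq:exchange} applies to $\alpha'$ and $\gamma'$. It remains to bound $|\xi|$.

Let $h$ and $x$ be the elements represented by $\beta$ and $\xi$, so that $d(x,hx)=O(\|\pi\|+1)$. Let $Y$ be the set of elements represented by the reduced paths $\beta'$ in $B$ which start where $\beta$ does. Applying \eqref{eq:exchange} to the paths $\xi^{-1}\beta'$ we get $|\xi|\le8r(d(x,Y)+2)$. The set $Y$ is quasiconvex and $h$-invariant, and if $y\in Y$ is nearest to $x$, then $d(y,h^jy)\ge j/K_i-K_i$. Hence, for some $j=O(1)$, the projections of $x$ and $h^jx$ to $Y$ are so far apart that a geodesic from $x$ to $h^jx$ passes within $O(1)$ of $y$. Thus $d(x,Y)\le j\,d(x,hx)+O(1)$, and \eqref{eq:local} follows.
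\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
A free quasiconvex subgroup is carried by a tight graph, namely a bouquet of circles labeled by a basis. There are finitely many labeled graphs with at most $s$ edges, so the hypothesis of Lemma~\ref{tight} holds for $r=r_0$ and some function $\kappa$. Now apply Proposition~\ref{main}, and note that only finitely many elements have length at most $C$.
\end{proof}

Randomness enters through just one property. Fix $\ell$, and consider finite presentations whose relations are cyclically reduced words of length at most $\ell$. Such a presentation is \textit{$(\eps,M)$-sparse} if every family $Q$ of at most $M$ of its relations involves at least $\sum_{\rho\in Q}(|\rho|/2+\eps)$ distinct generators.

\begin{lemma}\label{sparse}
For all $\ell$ and $\eps>0$ there exist $\delta$ and $\kappa\colon\mathbb N\to\mathbb N$ such that for every $s$ the following holds when $M\ge M(\ell,\eps,s)$. Let $\Gamma$ be given by an $(\eps,M)$-sparse presentation $\langle S|R\rangle$.
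\begin{enumerate}
\item[(i)] The Cayley graph is $\delta$-hyperbolic and the presentation complex is aspherical.
\item[(ii)] Every subgroup carried by a graph with at most $s$ edges is carried by a $\kappa(s)$-tight graph with at most $\kappa(s)$ edges.
\item[(iii)] If $|R|>|S|$, then the quotient of $\Gamma$ by the normal closure of any $s$ generators is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a count which goes back to Ollivier (see \cite{O}). Let $D$ be a reduced van Kampen diagram with $|D|\le M$ faces, and let $Q_j$ be the family of relations which label at least $j$ of its faces. If a relation labels $j$ faces, then each of its letters appears on at least $j$ distinct edges. So the number $E$ of edges of $D$ satisfies
\begin{equation}\label{eq:count}
E\ge\sum_{j\ge1}(\text{number of generators involved in }Q_j)\ge P/2+\eps|D|,
\end{equation}
where $P$ is the sum of the perimeters of the faces. Since $2E=P+|\partial D|$, we get $|\partial D|\ge2\eps|D|\ge2\eps P/\ell$.

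The local-to-global principle \cite[Theorem~60]{O} states that if $|\partial D|\ge cP$ for all reduced diagrams with at most $M$ faces, where $M$ is large in terms of $c$ and $\ell$, then $|\partial D|\ge cP/2$ for all reduced diagrams. Hence $|D|\le\ell|\partial D|/\eps$ always holds, and the Cayley graph is $\delta(\ell,\eps)$-hyperbolic. Removing one face, we see that a reduced spherical diagram would have at most $\ell^2/\eps+1\le M$ faces. For such a diagram $2E=P$, contrary to \eqref{eq:count}. This proves (i).

Now take $U_0\subseteq S$ with $|U_0|\le s$. For $Q\subseteq R$ let $U(Q)$ consist of $U_0$ and all generators involved in $Q$. Among the families of at most $M$ relations choose $R'$ which minimizes
$$\psi(Q)=|U(Q)|-\sum_{\rho\in Q}(|\rho|/2+\eps/2),$$
and put $U=U(R')$. As $\eps|R'|/2\le\psi(R')\le\psi(\emptyset)\le s$, we have $|R'|\le2s/\eps\le M/2$ and $|U|\le s+2\ell s/\eps$. By minimality,
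\begin{itemize}
\item[$(*)$] every family $Q\subseteq R\setminus R'$ with $|Q|\le M/2$ involves at least $\sum_{\rho\in Q}(|\rho|/2+\eps/2)$ generators outside $U$.
\end{itemize}
By sparsity, in each non-empty subfamily of $R'$ some generator occurs exactly once. Eliminating such generators one at a time, we find that $F=\langle U|R'\rangle$ is free and that $|R'|\le|U|$.

For (ii), let $U_0$ be the set of labels of the given graph. We claim that a word $u$ which is geodesic in $F$ and has length at most $20\delta$ is geodesic in $\Gamma$. Let $v$ be a geodesic word equal to $u$ in $\Gamma$, and let $D$ be a reduced diagram for $uv^{-1}$. It has at most $40\delta\ell/\eps\le M/2$ faces. Call a face \textit{outer} if its relation is not in $R'$. Suppose that there are $k$ outer faces, of total perimeter $P'$, that $p$ of their sides are labeled in $U$, and that $E'$ edges of $D$ and $z$ letters of $v$ are labeled outside $U$. Then $2E'=P'-p+z$. On the other hand, $(*)$ and the argument for \eqref{eq:count} give $2E'\ge P'+\eps k$. Thus
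$$p+\eps k\le z.$$
The same count, with $z=0$, shows that no cycle labeled in $U$ encloses an outer face.

Consider the subcomplex of $D$ formed by the vertices, the edges labeled in $U$ and the faces which are not outer. By the last remark, its component containing $u$ is simply connected. The boundary word of this component is $uu'^{-1}$, where each letter of $u'$ comes from $v$ or from a side of an outer face. So $u=u'$ in $F$ and $|u'|\le|v|-z+p\le|v|$, which proves the claim.

Local geodesics are quasi-geodesics \cite[III.H.1.13]{BH}, so $F\to\Gamma$ is a quasi-isometric embedding with constants depending only on $\delta$. The given graph defines a finitely generated, hence undistorted, subgroup of the free group $F$, and a bouquet labeled by a basis of this subgroup is tight. Up to renaming the generators, there are only boundedly many possibilities for $U$, $R'$ and the graph. So the size and the tightness constant of the bouquet can be bounded in terms of $\ell$, $\eps$ and $s$. This proves (ii).

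For (iii), let $U_0$ be the given set of generators. Delete the letters of $U$ from the relations in $R\setminus R'$ and reduce the resulting words cyclically. We get a presentation of $\Gamma/\ncl{U}$. Each cancellation shortens a relation by two and removes at most one generator from any family containing it. By $(*)$, the new presentation is therefore $(\eps/2,M/2)$-sparse, and by (i) its complex is aspherical. Its Euler characteristic is
$$1-(|S|-|U|)+(|R|-|R'|)\ge2.$$
Hence $\Gamma/\ncl{U}$ is non-trivial and torsion-free, and so it is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume that $\eps<1/2$. Take $\delta$ and $\kappa$ from Lemma~\ref{sparse} for $\ell=3$ and $\eps/2$. Then take $K$ from Lemma~\ref{tight} for $r=r_0$, and $C$ from Proposition~\ref{main}. Put $C_1=\lceil r_0C\rceil$ and $M=M(3,\eps/2,s)$, where $s=\max\{K,C_1\}$; we may assume that $M(3,\eps/2,s)$ is increasing in $s$. None of these constants depends on $n$.

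There are at least $n^3$ cyclically reduced words of length three, so $k$ given words all belong to $R$ with probability at most $n^{-(3/2+\eps)k}$. For $k\le M$ there are $O(n^j)$ families of $k$ words involving $j$ generators. The expected number of such families in $R$ with $j<(3/2+\eps/2)k$ is thus $O(n^{-\eps/2})$, and a.a.s.\ the presentation of $\Gamma=\Gamma(n,t)$ is $(\eps/2,M)$-sparse.

On this event Lemmas~\ref{sparse} and~\ref{tight} show that Proposition~\ref{main} applies. So for every $w$, either $\ncl{w}$ is free, or $w$ is conjugate to a word involving at most $C_1$ generators.

It remains to show that $\Gamma/\ncl{w}$ is always infinite. This property is preserved when relations are removed from $R$, so we may assume that $t=\lfloor n^{3/2-\eps}\rfloor>n$. If $w$ is conjugate to a word in at most $C_1$ generators, we use Lemma~\ref{sparse}(iii). Otherwise $\ncl{w}$ is free. By Lemma~\ref{sparse}(i), a subgroup of finite index $i$ in $\Gamma$ has Euler characteristic $i(1-n+t)\ge2$, so it is not free. Hence $\ncl{w}$ has infinite index.
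\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In view of Theorem~\ref{th1} and \.Zuk's results, we only have to check that the group is perfect. We generate the relations in two stages of nearly equal size. After the first one the group a.a.s.\ has property (T). Its abelianization is then finite, and of order at most $3^n$ by Hadamard's inequality. Furthermore, with probability at least $1-\sum_{j\ge1}n^je^{-jt/5n}=1-o(1)$, for each non-empty set $U$ of at most $n/2$ generators some relation has exactly one letter from $U\cup U^{-1}$. So there are fewer than $3^n$ non-zero homomorphisms $\theta$ to $\mathbb R/\mathbb Z$, and each is non-zero on more than half of the generators.

Such a $\theta$ vanishes on a random word of length three with probability at most $0.9+o(1)$. This is clear if no value is taken on more than $90\%$ of $S\cup S^{-1}$. If some value $a$ is, then $a=-a\ne0$, and most words have the value $3a\ne0$. Hence the expected number of homomorphisms which survive the second stage is at most $3^n(0.91)^{\lfloor t/2\rfloor}=o(1)$.
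\end{proof}

Our result gives only the lower bound two for the weight. We expect that much more is true.

\begin{conj*}
For all $\eps>0$ and $k$, if $t\le n^{3/2-\eps}$, then a.a.s.\ the weight of $\Gamma(n,t)$ is greater than $k$.
\end{conj*}

We cannot prove this even for $k=2$. The obstacle is Lemma~\ref{frei}, which has no direct analogue for several relations: two long words $v$ and $va$ have the letter $a$ as a consequence.

Let us add that Lemma~\ref{sparse} was proved for relations of any bounded length. For fixed $\ell\ge3$ and $d<1/2$, a random set of $\lfloor(2n-1)^{d\ell}\rfloor$ cyclically reduced words of length $\ell$ is a.a.s.\ $((1-2d)\ell/4,M)$-sparse for every $M$, by the same first moment computation. Hence Theorem~\ref{th1} holds for these random groups as well.

\begin{thebibliography}{99}

\bibitem{AFL} S.~Antoniuk, E.~Friedgut, T.~\L uczak, \textit{A sharp threshold for collapse of the random triangular group}, Groups Geom. Dyn. 11 (2017), 879--890.

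\bibitem{ALS} S.~Antoniuk, T.~\L uczak, J.~\'Swi\c{a}tkowski, \textit{Collapse of random triangular groups: a closer look}, Bull. Lond. Math. Soc. 46 (2014), 761--764.

\bibitem{AO} G.~N.~Arzhantseva, A.~Yu.~Olshanskii, \textit{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes 59 (1996), 350--355.

\bibitem{BH} M.~R.~Bridson, A.~Haefliger, \textit{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{CL} L.~Chen, Y.~Lodha, \textit{The Wiegold problem and free products of left-orderable groups}, arXiv:2510.26073.

\bibitem{CDP} M.~Coornaert, T.~Delzant, A.~Papadopoulos, \textit{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{DGO} F.~Dahmani, V.~Guirardel, D.~Osin, \textit{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no.~1156.

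\bibitem{D} T.~Delzant, \textit{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. 83 (1996), 661--682.

\bibitem{Ga} D.~Gaboriau, \textit{G\'en\'erateurs ind\'ependants pour les syst\`emes d'isom\'etries de dimension un}, Ann. Inst. Fourier 47 (1997), 101--122.

\bibitem{KW} I.~Kapovich, R.~Weidmann, \textit{Freely indecomposable groups acting on hyperbolic spaces}, Internat. J. Algebra Comput. 14 (2004), 115--171.

\bibitem{KK} M.~Kotowski, M.~Kotowski, \textit{Random groups and property (T): \.Zuk's theorem revisited}, J. Lond. Math. Soc. 88 (2013), 396--416.

\bibitem{LW1} L.~Louder, H.~Wilton, \textit{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. 60 (2017), 604--612.

\bibitem{LW2} L.~Louder, H.~Wilton, \textit{Negative immersions for one-relator groups}, Duke Math. J. 171 (2022), 547--594.

\bibitem{O} Y.~Ollivier, \textit{A January 2005 Invitation to Random Groups}, Ensaios Matem\'aticos 10, Sociedade Brasileira de Matem\'atica, 2005.

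\bibitem{Z} A.~\.Zuk, \textit{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003), 643--670.

\end{thebibliography}

\end{document}
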